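\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Hs}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\Ca}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\vf}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Energy growth at almost every frequency]{On energy growth for the quantum harmonic oscillator on $\R^d$ at almost every forcing frequency}
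\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every large enough dimension we construct an arbitrarily small real potential $V$, smooth and tending to zero at infinity with all its derivatives, such that
$$i\p_tu=\tfrac12(-\Delta+|x|^2)u+V(\om t,x)u,\qquad x\in\R^d,$$
is unstable for \emph{almost every} frequency vector $\om\in\R^n$. The Sobolev norm of order $s$ of a generic smooth solution is $t^{s/2+o(1)}$, which is the largest possible exponent, and the Floquet operator has absolutely continuous spectrum. In particular the equation is not reducible. The potential is entire in the angles when $n\ge2$ and $d\ge16$. It can be taken time periodic and Gevrey when $d\ge12$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

This paper is about the Schr\"odinger equation
\begin{equation}\label{LS}
i\p_tu=H_0u+\eps V(\om t,x)u,\qquad H_0=\tfrac12(-\Delta+|x|^2),\quad x\in\R^d,
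\end{equation}
where $V$ is a real function on $\T^n\times\R^d$, $\T=\R/2\pi\Z$, and $\om\in\R^n$. KAM theory suggests that a small forcing can pump energy into this system only for exceptional frequencies. We show that in high dimension this is false, even for potentials that are analytic in time and vanish at infinity.

The stability theory of \eqref{LS} began in dimension one, with Enss \& Veseli\'c \cite{EV} and Combescure \cite{Com}. It was developed by Wang \cite{Wang}, Gr\'ebert \& Thomann \cite{GT} and Bambusi \cite{Bam}. Gr\'ebert \& Paturel \cite{GP}, following the work of Eliasson \& Kuksin \cite{EK} on the torus, treated every dimension. They assume that $V$ is analytic in the angles with values in a weighted Sobolev space. For small $\eps$, and outside a set of frequencies whose measure tends to zero with $\eps$, they obtain three conclusions: the equation is reducible to an autonomous one, the Sobolev norms stay bounded, and the Floquet spectrum is pure point. Liang \& Wang \cite{LW} proved that it is enough for $V$ to decay like a large negative power of $\log|x|$.

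Eliasson asked in 2011, for $d=1$, whether reducibility survives when $V$ is smooth and only bounded (see \cite{HW}). Haus \& Wang \cite{HW} proved that it does if $\p_xV$ grows sublinearly. In any dimension, Bambusi, Gr\'ebert, Maspero \& Robert proved reducibility for quadratic perturbations \cite{BGMR1}. They also proved that Sobolev norms grow more slowly than any power of $t$, for almost every $\om$, when the perturbation is a pseudodifferential operator of Shubin class and of lower order than $H_0$ \cite{BGMR2}.

The known examples of instability are of a different nature. Graffi \& Yajima \cite{GY} obtain absolutely continuous spectrum, and Delort \cite{Del} and Maspero \cite{Mas} obtain polynomial growth, by forcing at a resonant frequency. The potentials of Faou \& Rapha\"el \cite{FR} are not quasiperiodic in time. The perturbations in \cite{LZZ} are unbounded. To our knowledge, no bounded potential in \eqref{LS} was known to produce unbounded solutions, or continuous Floquet spectrum, for a set of frequencies of positive measure.

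\medskip

Let us fix the notation. For $s\in\R$, $\Hs^s$ is the scale of spaces with norms $\|u\|_s=\|H_0^{s/2}u\|_{L^2}$. The Floquet operator is
$$K=-i\om\cdot\p_\vf+H_0+\eps V(\vf,x)\qquad\text{on } L^2(\T^n\times\R^d).$$

\begin{definition}
Let $\theta,\kappa>0$. A real function $V=\sum_{k\in\Z^n}\hat V_k(x)e^{ik\cdot\vf}$ belongs to $\V_{\theta,\kappa}$ if, for every $m\in\N$,
$$[V]_m:=\sum_{k\in\Z^n}e^{|k|^\theta}\max_{|\alpha|\le m}\ \sup_{x\in\R^d}\ \big(\log(2+|x|)\big)^\kappa\,|\p_x^\alpha\hat V_k(x)|<\infty .$$
\end{definition}

Such a potential is entire in $\vf$ if $\theta>1$, and of Gevrey class $1/\theta$ if $\theta<1$. Our main result is the following.

\begin{theorem}\label{thm:LS}
Let $n_0\in\{1,2\}$, and assume that
\begin{equation}\label{hyp}
n\ge n_0,\qquad d\ge 8+4n_0,\qquad \theta(1+\kappa)<n_0 .
\end{equation}
Let $\mathcal E\subset\R\setminus\{0\}$ be a countable set, and let $m\in\N$ and $\eta>0$. There exist $V\in\V_{\theta,\kappa}$ with $[V]_m\le\eta$, and a set $\mathcal D\subset\R^n$ of full Lebesgue measure, such that the following holds for all $\eps\in\mathcal E$ and $\om\in\mathcal D$.
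\begin{enumerate}
\item[(i)] There is a countable family of nonzero vectors of $L^2(\R^d)$ such that, if $u(0)\in\mathcal S(\R^d)$ is orthogonal to none of them, the solution of \eqref{LS} satisfies
$$\lim_{t\to+\infty}\frac{\log\|u(t)\|_s}{\log t}=\frac s2\qquad\text{for all }s>0 .$$
\item[(ii)] The absolutely continuous spectrum of $K$ is not empty. If $n\ge2$ it is equal to $\R$.
\end{enumerate}
\end{theorem}

The data in (i) form a dense $G_\delta$ subset of the Schwartz space. No potential with bounded derivatives can give a larger exponent than $s/2$ (Lemma \ref{upper}).

With $n_0=2$ the theorem gives, for $d\ge16$ and any $\kappa<1$, a potential which is entire in $\vf$ and is $O((\log|x|)^{-\kappa})$ with all its derivatives. With $n_0=1$ it gives, for $d\ge12$, a time periodic potential in any prescribed Gevrey class of index larger than one.

Denote by $U(t;\vf)$ the propagator from time $0$ to time $t$ for the potential $\eps V(\vf+\om t,x)$. Theorem \ref{thm:LS} excludes even a very weak form of reducibility.

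\begin{corollary}\label{cor}
Let $V$, $\eps$ and $\om$ be as in Theorem \ref{thm:LS}. There is no self-adjoint operator $H_\infty$ with pure point spectrum, and no strongly measurable family $\Psi(\vf)$ of unitary operators on $L^2(\R^d)$, such that
$$U(t;\vf)=\Psi(\vf+\om t)^{-1}e^{-itH_\infty}\Psi(\vf)\qquad\text{for each $t$ and almost every }\vf .$$
\end{corollary}

Take $\mathcal E=\{1,\frac12,\frac13,\dots\}$. Then the three conclusions of \cite{GP} all fail, for one potential, for arbitrarily small couplings and for almost every frequency. So the multidimensional form of Eliasson's question has a negative answer, and the assumption of logarithmic decay in \cite{LW} cannot be replaced by $V\to0$. The subpolynomial bound of \cite{BGMR2} also fails for potentials with bounded derivatives.

\medskip

We now describe the idea of the proof. A Gaussian wave packet gains energy if it feels a force oscillating at the frequency $1$ of the oscillator. A potential $V(\om t,x)$ has no such frequency, and it is chosen before $\om$. We therefore let the position of the packet supply the missing information, and we split the space variables in three groups.
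\begin{itemize}
\item A \emph{clock}. A small static potential makes the orbit precess, so that the position determines $t$ up to a few periods.
\item A \emph{memory}. Its position encodes a small cell containing $\om$. Together with the clock and the angle $\om t$, it determines $t$ with great accuracy. The potential can then act on the packet as a prescribed, non quasiperiodic, quadratic Hamiltonian.
\item One or two \emph{probes}. They are displaced in proportion to the error made on $\om$. The displacement reveals the next digits of $\om$, which are then written in the memory.
\end{itemize}
As the energy grows the memory has room for more digits, and the process never stops. This is where the dimension is used.

Building a potential around a prescribed solution is the point of view of \cite{FR}. Turning time into a dynamical variable goes back to Howland \cite{How}, and to Feynman's clock \cite{Fey}. Programming a dynamics into a potential is in the spirit of \cite{Tao}. We use the classical Gaussian packets of \cite{Hag}, and Cook's method from scattering theory. The new ingredients are the realization of the clock by a small potential which is analytic in time, and the iterated measurement of the frequency.

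\begin{remark}
We do not expect the dimensions $12$ and $16$ to be optimal. The proof gives nothing for $d\le11$, and in particular nothing on Eliasson's question for $d=1$. It does not cover analytic potentials with a single frequency, nor an interval of couplings $\eps$.
\end{remark}

\section{Transport theorem.}

In this section we state a result on the existence of wave packets escaping to infinity inside a given cone. From now on \eqref{hyp} is assumed.

\subsection{Setting}

\noindent{\bf Coordinates.} We identify $\R^2$ with $\C$ and write
$$x=(z,w,y,x^\perp)\in\C^3\times\C^{n_0}\times\C^{n_0+1}\times\R^{d-8-4n_0}.$$
The variables $z$, $w$ and $y$ are the clock, the probes and the memory. A dot between two vectors is the real scalar product. To an open interval $\U\subset(1,2)$ we associate the cone
$$\Sigma(\U)=\{x\mid z_1\ne0,\ |z_2|/|z_1|\in\U\}.$$

\smallskip

\noindent{\bf Parameter.} Our potentials depend only on the first $n_0$ angles. For $n_0=2$ the parameter is $p=(p_1,p_2,p_3)$, where $(p_1,p_2)=(\om_1,\om_2)$ and $p_3$ is an initial phase. We put
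$$\vf_p(t)=(p_1t,\ p_2t+p_3)\in\R^2 .$$
For $n_0=1$ we have $p=p_1=\om_1$ and $\vf_p(t)=p_1t$. We write the formulas for $n_0=2$. When $n_0=1$, everything that refers to $p_2$, $p_3$, $\vf_2$ or $w_2$ is to be deleted.

\subsection{Two auxiliary lemmas}

The first lemma is standard. Its proof is recalled in Appendix \ref{appA}.

\begin{lemma}\label{gauss}
Let $W(t,x)=\frac12\sum_{r=1}^d(\Omega_r(t)-1)x_r^2-f(t)\cdot x+e(t)$ have smooth real coefficients on $[t_0,\infty)$. Assume that the solutions of $\ddot X_r+\Omega_rX_r=0$ with $X_r(t_0)=1$ and $\dot X_r(t_0)=i$ are bounded by $M$. Let $q$ solve $\ddot q+q+\nabla W(t,q)=0$. Then $i\p_t\Gamma=(H_0+W)\Gamma$ has a Gaussian solution with $\|\Gamma(t)\|_{L^2}=1$ and
$$\int_{|x-q(t)|\ge\rho}(1+|x-q(t)|^4)\,|\Gamma(t,x)|^2\,dx\le Ce^{-\rho^2/C}\qquad(\rho\ge0,\ t\ge t_0),$$
where $C$ depends only on $M$ and $d$. For each $t$, $\Gamma(t)$ depends continuously on $q$ and on the coefficients.
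\end{lemma}

The second lemma allows a trigonometric polynomial of low degree to tell apart successive turns of an orbit. It is proved in Appendix \ref{appB}.

\begin{lemma}\label{interp}
Let $b,c>0$ and $N\ge1$. There is $C$ such that the following holds for every large enough integer $Q$, with $D=Q^{1/n_0+2b}$. Assume that $\om\in\R^{n_0}$ satisfies
$$\dist(l\om,\Z^{n_0})\ge cQ^{-1/n_0-b}\qquad\text{for }l\in\Z,\ 0<|l|\le2Q .$$
Then there are real trigonometric polynomials $G_\alpha$ on $\T^{n_0}$, $|\alpha|<N$, of degree at most $CD$ and bounded by $C$, such that
$$\big|G_\alpha(\psi-2\pi l\om)-\delta_{l,0}\,\psi^\alpha\big|\le C(D|\psi|)^N\qquad\text{for }|\psi|\le1,\ |l|\le Q .$$
\end{lemma}

\subsection{The transport Theorem}

\begin{theorem}\label{thm:main}
Let $\ga\in(\frac25,\frac12)$ be rational, let $\mathcal O\subset\R^{n_0}$ be a closed cube of side one, and let $\U\subset(1,2)$ be a nonempty open interval. Let $m\in\N$ and $\eta>0$. There exist
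\begin{itemize}
\item a potential $V\in\V_{\theta,\kappa}$, depending only on the first $n_0$ angles and vanishing for $x\notin\Sigma(\U)$, with $[V]_m\le\eta$;
\item a compact set $\Ca=\mathcal O'\times\Phi$, where $\mathcal O'\subset\mathcal O$ satisfies $\meas(\mathcal O\setminus\mathcal O')\le\eta$, and $\Phi\subset[-\frac12,\frac12]$ contains $0$ and has positive measure (for $n_0=1$, $\Ca=\mathcal O'$);
\item constants $t_0$ and $C$, and Gaussians $\Gamma_p(t)$ of norm one in $L^2$, defined for $t\ge t_0$, smooth in $t$ and continuous in $p\in\Ca$,
\end{itemize}
such that, for all $p\in\Ca$ and $t\ge t_0$,
\begin{align}
\big\|\big(i\p_t-H_0-V(\vf_p(t),\cdot)\big)\Gamma_p(t)\big\|_{L^2}&\le Ct^{-3},\label{res}\\
\|\Gamma_p(t)\|_{L^2(\R^d\setminus\Sigma_t)}&\le Ct^{-3},\label{loc}
\end{align}
where $\Sigma_t=\{x\in\Sigma(\U)\mid \ ||z_1|-t^\ga|\le t^\ga/100\}$.
\end{theorem}

The proof occupies Section \ref{sec:proof}.

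\section{Applications to the quantum harmonic oscillator on $\R^d$}

\subsection{The upper bound}

Multiplication by a function with bounded derivatives of all orders is bounded on every $\Hs^s$. This follows from the Leibniz rule for $s\in\N$, and then from duality and interpolation. By the Duhamel formula, the flow of \eqref{LS} preserves every $\Hs^s$, hence also $\mathcal S(\R^d)$.

\begin{lemma}\label{upper}
If all derivatives of $V$ are bounded, the solutions of \eqref{LS} satisfy $\|u(t)\|_s\le C_s(1+|t|)^{s/2}\|u(0)\|_s$ for all $s\ge0$.
\end{lemma}

\begin{proof}
Let $H(t)=H_0+\eps V(\om t)$ and let $k\ge1$ be an integer. The operators $H^k-H_0^k$ and $\p_t(H^k)$ are sums of products with at most $k-1$ factors $H_0$. So they are bounded from $\Hs^{k-1}$ to $\Hs^{1-k}$, uniformly in $t$. For $E_k=\langle H^ku,u\rangle$ this gives
$$\big|E_k-\|u\|_k^2\big|+|\dot E_k|\le C\|u\|_{k-1}^2 .$$
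The estimate follows by induction on $k$ for integer $s$, and by interpolation in general.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LS} and Corollary \ref{cor}}

Enumerate as $(\eps_j,\ga_j,\mathcal O_j,l_j)_{j\ge1}$ all the quadruples made of an element of $\mathcal E$, a rational number in $(\frac25,\frac12)$, a unit cube of the lattice $\Z^{n_0}$, and a positive integer. Choose pairwise disjoint open intervals $\U_j\subset(1,2)$. Apply Theorem \ref{thm:main} to $\ga_j$, $\mathcal O_j$ and $\U_j$, with $m$ replaced by $m+j$ and $\eta$ replaced by $\min(1/l_j,\,2^{-j}|\eps_j|\eta)$. This gives $V_j$ and $\mathcal O_j'$. We set
$$V=\sum_{j\ge1}\eps_j^{-1}V_j .$$
The series converges for every norm $[\,\cdot\,]_{m'}$, and $[V]_m\le\eta$.

For fixed $\eps$ and $\ga$, the sets $\mathcal O'_j$ with $(\eps_j,\ga_j)=(\eps,\ga)$ cover almost all of $\R^{n_0}$. Let $\mathcal D$ be the set of $\om\in\R^n$ with rationally independent components whose first $n_0$ components are covered for every pair $(\eps,\ga)$. It has full measure.

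Fix $\eps\in\mathcal E$, $\om\in\mathcal D$, a rational $\ga\in(\frac25,\frac12)$, and a corresponding index $j$. Let $p=(\om_1,\om_2,p_3)$ with $p_3\in\Phi$. The difference $\eps V-V_j$ is bounded and vanishes on $\Sigma(\U_j)$. By \eqref{loc}, estimate \eqref{res} therefore holds for the potential $\eps V$. Let $U_p(t,t')$ be the propagator of $H_0+\eps V(\vf_p(t))$. Since $t^{-3}$ is integrable, the limit
$$u_p(t)=\lim_{t'\to+\infty}U_p(t,t')\Gamma_p(t')$$
exists in $L^2$, uniformly in $p$. It is a solution of norm one, continuous in $(p,t)$, and $\|u_p(t)-\Gamma_p(t)\|_{L^2}\le Ct^{-2}$. Hence
\begin{equation}\label{esc}
\|u_p(t)\|_{L^2(\R^d\setminus\Sigma_t)}\le Ct^{-2}\qquad(t\ge t_0).
\end{equation}

\smallskip
\noindent{\it Proof of (i).} Take $p_3=0$, so that $u_p$ solves \eqref{LS}. The vectors $u_p(0)$, one for each $\ga$, form our countable family. Let $u$ be a Schwartz solution with $\langle u(0),u_p(0)\rangle\ne0$. This scalar product is conserved, and $|x|\ge t^\ga/2$ on $\Sigma_t$. So \eqref{esc} gives
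$$|\langle u(0),u_p(0)\rangle|\le 2^st^{-\ga s}\big\||x|^su(t)\big\|_{L^2}+Ct^{-2}\|u(0)\|_{L^2}.$$
Since $\||x|^su\|_{L^2}\le C_s\|u\|_s$, we get $\|u(t)\|_s\ge ct^{\ga s}$ for large $t$, with $c>0$. We conclude by letting $\ga$ tend to $\frac12$ and using Lemma \ref{upper}.

\smallskip
\noindent{\it Proof of (ii).} Recall that
\begin{equation}\label{group}
(e^{-itK}f)(\vf+\om t)=U(t;\vf)f(\vf).
\end{equation}
Choose $t_1\in(0,1]$ with $t_1|\om_1|<2\pi$. The map $(t',p_3)\mapsto\vf_p(t')$ is injective from $[0,t_1]\times\Phi$ to $\T^{n_0}$, and its image has positive measure. Define $f\in L^2(\T^n;L^2(\R^d))$ by $f(\vf)=u_p(t')$ if the first $n_0$ components of $\vf$ are $\vf_p(t')$, and $f(\vf)=0$ otherwise. Then $f\ne0$.

By \eqref{group} and \eqref{esc}, for large $t$ the function $e^{-itK}f$ is supported in $\{||z_1|-t^\ga|\le t^\ga/50\}$, up to an error $O(t^{-2})$ in norm. The shells corresponding to $t$ and $2t$ are disjoint. Therefore
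$$\langle f,e^{-itK}f\rangle=\langle e^{-itK}f,e^{-2itK}f\rangle=O(t^{-2})\qquad(t\to+\infty).$$
The same bound holds as $t\to-\infty$, by complex conjugation. So the spectral measure of $f$ has an integrable Fourier transform, and is absolutely continuous. Finally, $K$ is unitarily equivalent to $K+\om\cdot k$ for all $k\in\Z^n$, and $\om\cdot\Z^n$ is dense in $\R$ when $n\ge2$. This proves Theorem \ref{thm:LS}.

\smallskip
If $\Psi$ and $H_\infty$ existed as in Corollary \ref{cor}, then by \eqref{group} the operator $K$ would be unitarily equivalent to $-i\om\cdot\p_\vf+H_\infty$. The latter has pure point spectrum, which contradicts (ii). \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{General strategy}

Time is divided into stages $[T_j,T_{j+1}]$, $j\ge j_0$, where $T_j=\Lambda^j$. During stage $j$ the parameter $p$ is known to lie in a cell $I$ of a grid $\I_j$. To this cell we attach a potential $W_I(\vf,x)$ which is quadratic in $x$ but not periodic in $\vf$. It feeds the clock, writes the label of $I$ in the memory, and then makes a new measurement of $p$.

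We first study the classical orbit $q(t)$ driven by these quadratic potentials. We then construct a single small potential $V$, periodic in $\vf$, which agrees with them near $(\vf_p(t),q(t))$ for all $p\in\Ca$ and all $t\ge t_0$.

\subsection{The parameters}

Choose a rational $a>0$ and a real $b>0$ so small that
\begin{equation}\label{ab}
6a\le1-2\ga,\qquad 9a\le5\ga-2,\qquad \theta(1+\kappa+4b)\Big(\frac1{n_0}+2b\Big)<1 .
\end{equation}
In particular $a<1/30$. Fix an integer $N\ge4/a$. Let $\Lambda\ge27$ be a power of $3$ such that $\Lambda^\ga$ and $\Lambda^a$ are also powers of $3$. We put
\begin{gather*}
\rho(t)=(\log t)^{\frac12+b},\qquad \sigma(t)=t^{-\ga}(\log t)^{-\frac12-\kappa-2b},\\
Q_j=\big\lceil(\log T_j)^{1+\kappa+4b}\big\rceil,\qquad D_j=Q_j^{1/n_0+2b}.
\end{gather*}
We fix a smooth nondecreasing function $h$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We also fix a smooth even function $\chi$ wit values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

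The integer $j_0$ is chosen last, as large as needed. Until the end of the construction, the constants $C$ and the symbols $O(\cdot)$ may depend on all the other data and on the orders of differentiation. They do not depend on $j_0$, $j$, $I$, $p$, $t$ or $x$. When the level $j$ is clear we write $T$ for $T_j$.

\smallskip

\noind{\bf Cells.} Let $\I_j$, $j\ge0$, be the subdivision of $\mathcal O\times[-\frac12,\frac12]$ into boxes with sides
$$\ell_{j,1}=T_j^{-1-\ga-a},\qquad \ell_{j,2}=T_j^{-1-a},\qquad \ell_{j,3}=T_j^{-a}.$$
These grids are nested. For $I\in\I_j$ we denote by $I^-\in\I_{j-1}$ its parent and by $p^I$ its center, and we write $\vf_I=\vf_{p^I}$. A cell has $\Lambda^{2+\ga+3a}$ children if $n_0=2$, and $\Lambda^{1+\ga+a}$ children if $n_0=1$. By \eqref{ab}, this number is at most $\lambda^{2n_0+2}$, where $\lambda=\Lambda^{\ga-a}$.

Given $c_0>0$, let $\Ca$ be the set of parameters $p\in\mathcal O\times[-\frac12,\frac12]$ such that, with $\om=(p_1,p_2)$:
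\begin{itemize}
\item $|p_1|\ge c_0$, and $\dist(l\om,\Z^{n_0})\ge c_0|l|^{-1/n_0-b}$ for all $l\in\Z\setminus\{0\}$;
\item for all $j\ge j_0$ and all $r$, the coordinate $p_r$ is at distance at least $T_j^{-a/2}\ell_{j,r}$ from the subdivision points of level $j$.
\end{itemize}
This is a compact product $\mathcal O'\times\Phi$. The first condition removes a set of measure $O(c_0)$, and the second a set of measure $O(T_{j_0}^{-a/2})$ in each coordinate. We fix $c_0$ small. Then, for $j_0$ large, $\meas(\mathcal O\setminus\mathcal O')\le\eta$ and $\meas\Phi>0$. Moreover $0\in\Phi$, because $\Lambda^a$ is odd, so that $0$ is the center of an interval at each level.

\emph{From now on we only consider cells that meet $\Ca$.} For $p\in\Ca$, let $I_j=I_j(p)\in\I_j$ be the cell containing $p$. It is a locally constant function of $p\in\Ca$. For a cell $I$ of level $j\ge j_0-1$ and for $\vf\in\R^{n_0}$, we define the estimated time
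$$\tau_I(\vf)=\vf_1/p_1^I .$$
If $p\in I$ and $0\le t\le CT$, then
\begin{equation}\label{err}
|\vf_p(t)-\vf_I(t)|\le CT^{-a},\qquad |\tau_I(\vf_p(t))-t|\le CT^{-\ga-a}.
\end{equation}

\subsection{The clock}

Pick $c_2\in\U$ and set $c_1=1$, $c_3=2^{-1/4}c_2$ and $(\beta_1,\beta_2,\beta_3)=(0,1,-\sqrt2)$. Then
\begin{equation}\label{zero}
\textstyle\sum_r\beta_rc_r^2=0 .
\end{equation}
Let $A$ be a primitive of $\sigma$. For $r=1,2,3$ we define
$$Z_r(t)=c_rt^\ga e^{i(t+\beta_rA(t))},\qquad \nu_r=1+\beta_r\sigma,\qquad F^z_r=\ddot Z_r+\nu_r^2Z_r .$$
The leading terms cancel in $F^z$. Hence $F^z$ and all its derivatives are $O(t^{\ga-1})$.

\begin{lemma}\label{clock}
Let $t\ge t'$ be large, and assume that $|Z(t)-Z(t')|\le40\rho(t)$ and $t-t'\in2\pi\Z$. Then $t-t'\le C(\log t)^{1+\kappa+3b}$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(t)$. The first component gives $t-t'\le C\rho t^{1-\ga}$. Thus $\Delta=A(t)-A(t')$ satisfies $0\le\Delta\le Ct^{1-2\ga}$. The two other components give
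$$|e^{i\Delta}-1|+|e^{i\sqrt2\Delta}-1|\le C\rho t^{-\ga}.$$
Let $l$ be the integer nearest to $\Delta/2\pi$. Then $\dist(\sqrt2\,l,\Z)\le C\rho t^{-\ga}$. If $l\ne0$, this distance is at least $1/(4|l|)\ge t^{2\ga-1}/C$, which is impossible because $3\ga>1$. So $l=0$, and $\sigma(t)(t-t')\le\Delta\le C\rho t^{-\ga}$.
\end{proof}

\subsection{The elementary step}

We now define the quadratic potential attached to a cell $I\in\I_j$.

\smallskip

\noindent{\bf Memory.} Give the children of each cell distinct digits in $\{0,\dots,\lambda-1\}^{2n_0+2}$. Define labels $e(I)\in\Z^{2n_0+2}\subset\C^{n_0+1}$ by $e=0$ at level $0$ and
$$e(I)=\lambda e(I^-)+\operatorname{digit}(I).$$
Distinct cells of the same level have distinct labels, and $|e(I)|\le CT^{\ga-a}$. With $h_T(t)=h(t/T-2)$, we put
$$v_I(t)=t^{a/2}\big[(1-h_T(t))\,e(I^-)+h_T(t)\,e(I)\big],\qquad Y_I=e^{it}v_I,\qquad F_I^y=\ddot Y_I+Y_I .$$
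For $T_j/2\le t\le2T_{j+1}$ we have $v_I^{(k)}=O(T^{\ga-k})$. So $F^y_I=e^{it}(\ddot v_I+2i\dot v_I)$ and all its derivatives are $O(T^{\ga-1})$. We also have
\begin{equation}\label{glue}
Y_I(t)=Y_{I^-}(t)\qquad\text{for }3T_{j-1}\le t\le2T_j .
\end{equation}
If $I$ and $J$ are distinct cells of level $j$, then
\begin{equation}\label{sepy}
|v_I(t)-v_J(t)|\ge t^{a/2}\qquad\text{if }I^-\ne J^-\text{ or }t\ge3T .
\end{equation}
This is clear for $t\ge3T$. In general the bracket defining $v_I$ equals
$$(1+(\lambda-1)h_T)\,e(I^-)+h_T\operatorname{digit}(I).$$
If $I^-\ne J^-$, some coordinate of the difference of the two brackets has modulus at least $1+(\lambda-1)h_T-(\lambda-1)h_T=1$.

\smallskip

\noindent{\bf Probes.} Fix real functions $g_0,g_1\in C_c^\infty((6,7))$ with
$$\textstyle\int g_0=\int sg_1(s)\,ds=1,\qquad \int g_1=\int sg_0(s)\,ds=0 .$$
For $\vf\in\R^{n_0}$ and $\tau=\tau_I(\vf)$, define $F^w_I(\vf)\in\C^{n_0}$ by
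\begin{align*}
F^w_{I,1}(\vf)&=2p_1^I\,T^{\ga+2a-1}g_1(\tau/T)\,e^{i\tau},\\
F^w_{I,2}(\vf)&=2i\,T^{2a-1}(g_1+ig_0)(\tau/T)\,e^{i\tau}\,(\vf_2-p_2^I\tau-p_3^I).
\end{align*}
For $p\in\Ca$ we set $s_{j,r}=(p_r-p_r^{I_j})/\ell_{j,r}$ and
$$d_j(p)=T_j^a\,(s_{j,1},\ s_{j,2}+is_{j,3})\in\C^{n_0},\qquad R_j(p)=\sum_{j'=j_0}^jd_{j'}(p)=O(T_j^a).$$

\begin{lemma}\label{probe}
Let $j\ge j_0$, $p\in\Ca$ and $f(t)=F^w_{I_j}(\vf_p(t))$. Then $\int|f|=O(T^{\ga+2a})$, and
$$\frac1{2i}\int e^{-it}f(t)\,dt=d_j(p)+O(T^{-a}),\qquad \int e^{it}f(t)\,dt=O(T^{-a}).$$
If $p,\tilde p\in\Ca$ lie in distinct children of the same cell of $\I_j$, then
\begin{equation}\label{sepw}
|R_j(p)-R_j(\tilde p)|\ge T_j^{a/2}/C .
\end{equation}
\end{lemma}

\begin{proof}
Let $I=I_j$. Along the orbit, $\tau=(1+\mu)t$ with $\mu=(p_1-p_1^I)/p_1^I$, and $T\mu=O(T^{-\ga-a})$. We use the variable $s=\tau/T$. For the first component,
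\begin{align*}
\frac1{2i}\int e^{-it}f_1\,dt&=\frac{-ip_1^IT^{\ga+2a}}{1+\mu}\int g_1(s)e^{isT\mu/(1+\mu)}\,ds\\
&=p_1^IT^{\ga+2a}\big(T\mu+O(T^2\mu^2)\big)=T^as_{j,1}+O(T^{-\ga}).
\end{align*}
On the support of $f$ we have $e^{i(\tau-t)}=1+O(T^{-\ga-a})$. The last factor of $f_2$ is
$$(p_2-p_2^I)\tau+(p_3-p_3^I)+O(T^{-\ga-a})=T^{-a}(s\,s_{j,2}+s_{j,3})+O(T^{-\ga-a}).$$
By the choice of $g_0$ and $g_1$, we obtain
$$\frac1{2i}\int e^{-it}f_2\,dt=T^a(s_{j,2}+is_{j,3})+O(T^{a-\ga}).$$
In $\int e^{it}f\,dt$ the phase $t+\tau$ is not stationary, and one integration by parts gives $O(T^{\ga+2a-1})$. The bound on $\int|f|$ is immediate.

The points $p$ and $\tilde p$ lie in the same cells at all levels $j'\le j$. So the real coordinate of $R_j(p)-R_j(\tilde p)$ corresponding to $p_r$ equals
$$(p_r-\tilde p_r)\sum_{j'=j_0}^jT_{j'}^a/\ell_{j',r}.$$
By the definition of $\Ca$, there is $r$ with $|p_r-\tilde p_r|\ge2T_{j+1}^{-a/2}\ell_{j+1,r}$. This gives \eqref{sepw}.
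\end{proof}

\noindent{\bf The quadratic potential.} Let $I\in\I_j$, $j\ge j_0$. With $\tau=\tau_I(\vf)$, we set
\begin{align*}
W_I(\vf,x)&=\frac12\sum_{r=1}^3(\nu_r(\tau)^2-1)\big(|z_r|^2-c_r^2\tau^{2\ga}\big)\\
&\qquad-F^z(\tau)\cdot z-F_I^y(\tau)\cdot y-F^w_I(\vf)\cdot w,\\
\zeta_I(\vf)&=h(\tau_{I^-}(\vf)-T_j)-h(\tau_I(\vf)-T_{j+1}).
\end{align*}
The cutoff $\zeta_I$ takes values in $[0,1]$ and has bounded derivatives. It vanishes unless $T_j-1\le\tau\le T_{j+1}+1$, and it equals $1$ on the support of $F_I^w$. Products with $\zeta_I$ are extended by zero outside its support.

Let $t_0=\frac{11}2T_{j_0}$. For $p\in\Ca$ and $t\ge t_0$ the following sum telescopes:
\begin{equation}\label{tele}
\sum_{j\ge j_0}\zeta_{I_j}(\vf_p(t))=1 .
\end{equation}
We define the quadratic potential
$$W_p(t,x)=\sum_{j\ge j_0}(\zeta_{I_j}W_{I_j})(\vf_p(t),x).$$

\subsection{Iterative lemma}

For $p\in\Ca$, let $q(t)=(z(t),w(t),y(t),0)$ be the solution of $\ddot q+q+\nabla W_p(t,q)=0$ which has the same position and velocity at time $t_0$ as the curve $(Z(t),0,Y_{I_{j_0}}(t),0)$.

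\begin{lemma}\label{orbit}
If $j_0$ is large enough, $W_p$ satisfies the assumption of Lemma \ref{gauss} with $M$ independent of $p$. Moreover, for $t\ge t_0$:
\begin{enumerate}
\item[(i)] $|z(t)-Z(t)|\le1$;
\item[(ii)] if $j\ge j_0$ and $T_j/2\le t\le2T_{j+1}$, then $|y(t)-Y_{I_j}(t)|\le1$ and $|w(t)|\le CT_j^{\ga+2a}$;
\item[(iii)] if $j>j_0$ and $T_j/2\le t\le\frac{11}2T_j$, then $|e^{-it}w(t)-R_{j-1}(p)|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tau_j$ and $\zeta_j$ for the values of $\tau_{I_j}$ and $\zeta_{I_j}$ at $\vf_p(t)$. By \eqref{err}, $\tau_j-t=O(t^{-\ga-a})$ whenever $\zeta_j\ne0$. By \eqref{tele}, the clock solves
$$\ddot z_r+\Omega_rz_r=\sum_j\zeta_jF^z_r(\tau_j),\qquad \Omega_r=\sum_j\zeta_j\nu_r(\tau_j)^2=\nu_r(t)^2+O(t^{-1-2\ga-a}).$$
All the other variables have frequency $1$. If $\ddot X+\Omega_rX=0$, then $E=|\dot X|^2+\nu_r^2|X|^2$ satisfies $|\dot E|\le Ct^{-1-\ga}E$. So the propagator of this equation is uniformly bounded on $[t_0,\infty)$, which gives the first assertion. Next,
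$$\Big(\frac{d^2}{dt^2}+\Omega_r\Big)(z_r-Z_r)=\sum_j\zeta_j\big(F_r^z(\tau_j)-F^z_r(t)\big)-(\Omega_r-\nu_r^2)Z_r=O(t^{-1-a}).$$
Hence $|z-Z|\le Ct_0^{-a}$, and (i) follows.

By \eqref{glue}, there is a smooth curve $Y$ which equals $Y_{I_j}$ on $[3T_{j-1},2T_{j+1}]$ for every $j\ge j_0$. In the same way,
$$\Big(\frac{d^2}{dt^2}+1\Big)(y-Y)=\sum_j\zeta_j\big(F_{I_j}^y(\tau_j)-F^y_{I_j}(t)\big)=O(t^{-1-a}),$$
so that $|y-Y|\le Ct_0^{-a}$.

Finally, with $f(t)=\sum_{j\ge j_0}F^w_{I_j}(\vf_p(t))$,
$$w(t)=\frac1{2i}\int_{t_0}^t\big(e^{i(t-t')}-e^{-i(t-t')}\big)f(t')\,dt' .$$
The $j$-th term of $f$ is supported in $(\frac{11}2T_j,8T_j)$, and $8T_{j-1}\le T_j/2$. The remaining estimates follow by summing those of Lemma \ref{probe} over the stages.
\end{proof}

\subsection{Construction of the potential}

The quadratic part of $W_I$ is too large to be produced by the time dependent part of $V$. We produce it, up to a power small error, by a static potential.

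\smallskip

\noindent{\bf The static part.} Put $t_z=|z_1|^{1/\ga}$ and $B(z)=\sum_r\beta_r|z_r|^2$. Define
\begin{gather*}
S(x)=\sigma(t_z)B(z)\chi_0(x),\\
\chi_0(x)=\Big(1-\chi\Big(\frac{4|z_1|}{T_{j_0}^\ga}\Big)\Big)\,\chi\Big(\frac{|(w,y,x^\perp)|}{|z_1|^2}\Big)\prod_{r=2,3}\chi\Big(\frac{|z_r|-c_r|z_1|}{100\rho(t_z)}\Big).
\end{gather*}
For $j_0$ large, $\supp\chi_0\subset\Sigma(\U)$. All derivatives of $\chi_0$ are bounded. On its support we have $|x|\le C|z_1|^2$, the derivatives of $B$ are $O(|z_1|)$, and $B=O(\rho(t_z)|z_1|)$ by \eqref{zero}. Thus $\p_x^\alpha S=O((\log|x|)^{-\kappa-b})$, and for every $m'$
\begin{equation}\label{estS}
[S]_{m'}\le C(\log T_{j_0})^{-b}.
\end{equation}

\smallskip

\noindent{\bf Cutoffs.} Let $I\in\I_j$. If $j>j_0$, choose a smooth function $\chi_I^w$ on $\C^{n_0}$, with values in $[0,1]$ and uniformly bounded derivatives. We take it equal to $1$ within distance $T^{a/4}$ of the set $R_{j-1}(I\cap\Ca)$, and supported within distance $2T^{a/4}$ of this set. If $j=j_0$, set $\chi_I^w=0$.

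For $t\in\mathcal J_j:=[T_j-2,\ T_{j+1}+2]$, define
\begin{align*}
\tilde\chi_I(t,x)&=\chi\Big(\frac{|e^{-it}y-v_I(t)|}{T^{a/4}}\Big)\,\chi\Big(\frac{|(w,x^\perp)|}{T^{\ga+3a}}\Big)\\
&\qquad\times\Big[h\Big(\frac tT-4\Big)+\Big(1-h\Big(\frac tT-4\Big)\Big)\chi_I^w(e^{-it}w)\Big],\\
\chi_I(t,x)&=\chi\Big(\frac{|z-Z(t)|}{10\rho(t)}\Big)\,\tilde\chi_I(t,x).
\end{align*}
We record two facts, valid for $j_0$ large.
\begin{itemize}
\item[(a)] For fixed $j$ and $t$, the functions $\tilde\chi_I(t,\cdot)$, $I\in\I_j$, have pairwise disjoint supports. This follows from \eqref{sepy} if the parents differ or if $t\ge3T$. In the remaining case $h(t/T-4)=0$, and it follows from \eqref{sepw} (or from $\chi^w_I=0$ if $j=j_0$).
\item[(b)] $\chi_0=1$ near $\supp\chi_I(t,\cdot)$. Indeed, on this support $||z_r|-c_r|z_1||\le60\rho(t)$, $|z_1|=t^\ga+O(\rho(t))$ and $|(w,y,x^\perp)|\le CT^{\ga+3a}$.
\end{itemize}

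It remains to produce the correction
$$E_I(\vf,x)=\zeta_I(\vf)\big(W_I(\vf,x)-S(x)\big).$$

\begin{lemma}\label{small}
Let $I\in\I_j$, $t\in\mathcal J_j$, $x\in\supp\chi_I(t,\cdot)$ and $|\vf-\vf_I(t)|\le1$. Then, for all multi-indices $\alpha$ and $\alpha'$,
$$|\p_\vf^\alpha\p_x^{\alpha'}E_I(\vf,x)|\le CT^{-a}.$$
\end{lemma}

\begin{proof}
Here $\tau=\tau_I(\vf)=t+O(1)$. By \eqref{zero} and (b),
\begin{align*}
W_I-S&=\big(\sigma(\tau)-\sigma(t_z)\big)B(z)+\frac{\sigma(\tau)^2}2\sum_r\beta_r^2\big(|z_r|^2-c_r^2\tau^{2\ga}\big)\\
&\qquad-F^z\cdot z-F^y_I\cdot y-F^w_I\cdot w .
\end{align*}
With $\rho=\rho(t)$ we have $|z_r|=c_r\tau^\ga+O(\rho)$. So $B$ and $|z_r|^2-c_r^2\tau^{2\ga}$ are $O(\rho T^\ga)$, and their derivatives are $O(T^\ga)$. On the other hand, $\sigma(\tau)-\sigma(t_z)$ and $\sigma(\tau)^2$ are $O(\rho T^{-2\ga})$, together with their derivatives. Thus the first two terms and their derivatives are $O(\rho^2T^{-\ga})$.

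The next two terms and their derivatives are $O(T^{2\ga-1})$. For the last term the bound is $O(T^{\ga+2a-1}T^{\ga+3a})$. We conclude by \eqref{ab}.
\end{proof}

\noindent{\bf The oscillating part.} Let $I\in\I_j$ and $\om^I=(p_1^I,p_2^I)$. Since $I$ meets $\Ca$ and $Q_j$ is only a power of $\log T_j$, the vector $\om^I$ satisfies the assumption of Lemma \ref{interp} with $Q=Q_j$ and $c=c_0/4$. Let $G_{I,\alpha}$ be the resulting polynomials. We define
\begin{equation}\label{V}
\begin{gathered}
V=S+\sum_{j\ge j_0}V^{(j)},\\
V^{(j)}(\vf,x)=\sum_{I\in\I_j}\ \sum_{t\in\mathcal J_j\cap(\arg z_1+2\pi\Z)}\chi_I(t,x)\,P_I(t,\vf,x),\\
P_I(t,\vf,x)=\sum_{|\alpha|<N}\frac1{\alpha!}(\p_\vf^\alpha E_I)(\vf_I(t),x)\,G_{I,\alpha}\big(\vf-\vf_I(t)\big),
\end{gathered}
\end{equation}
with $V^{(j)}=0$ where $z_1=0$. Each $V^{(j)}$ is a real trigonometric polynomial in $\vf$. It is smooth in $x$, because $P_I$ vanishes for $t$ near the ends of $\mathcal J_j$ and $z_1\neq0$ on the support of $\chi_I$. By (b), $V$ vanishes outside $\Sigma(\U)$.

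\begin{lemma}\label{norm}
For $j_0$ large, $V\in\V_{\theta,\kappa}$ and $[V]_m\le\eta$.
\end{lemma}

\begin{proof}
By Lemma \ref{clock} and (a), at most $2Q_j+1$ pairs $(I,t)$ contribute to $V^{(j)}$ or to its derivatives at a given point $x$. In each term, $t=t(x)$ is locally a branch of $\arg z_1$. Its derivatives of order $k\ge1$ are $O(T^{-\ga k})$.

On the support of $\chi_I$, the vectors $Z(t)$ and $y$ are $O(T^\ga)$. So is $w$ wherever $\chi^w_I(e^{-it}w)\ne0$. It follows that $x\mapsto\chi_I(t(x),x)$ has bounded derivatives. The same holds for $e^{-ik\cdot\vf_I(t(x))}$ when $|k|\le CD_j$. Using Lemma \ref{small}, and $|x|\le T$ on the support, we get for every $m'$
$$[V^{(j)}]_{m'}\le CQ_jD_j^{n_0}e^{CD_j^\theta}(\log T_j)^\kappa\,T_j^{-a}.$$
By \eqref{ab}, $D_j^\theta=o(\log T_j)$. So the right-hand side is $O(T_j^{-a/2})$. We sum over $j$ and add \eqref{estS}.
\end{proof}

\subsection{Comparison along the orbit and end of the proof}

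\begin{lemma}\label{match}
For $j_0$ large, all $p\in\Ca$, all $t\ge t_0$ and all $x$ with $|x-q(t)|\le\rho(t)$,
$$|V(\vf_p(t),x)-W_p(t,x)|\le Ct^{-3}.$$
\end{lemma}

\begin{proof}
Write $\rho=\rho(t)$, and let $t_*$ be the element of $\arg z_1+2\pi\Z$ nearest to $t$. Lemma \ref{orbit}(i) gives $|z-Z(t)|\le2\rho$. Since $|\dot Z|\le2.9\,t^\ga$ near $t$, we deduce
\begin{equation}\label{tstar}
|t_*-t|\le(2+o(1))\rho t^{-\ga},\qquad |z-Z(t_*)|\le10\rho(t_*).
\end{equation}

\smallskip
\noindent{\it Step 1: the right cell is read.} Let $j\ge j_0$, and let $t'=t_*+2\pi l\in\mathcal J_j$ with $|l|\le Q_j$. We claim that
\begin{equation}\label{read}
\tilde\chi_{I_j}(t',x)=1 .
\end{equation}
We have $T_j/2\le t\le2T_{j+1}$, $e^{-it'}=e^{-it_*}$ and $|y|\le CT^\ga$. By Lemma \ref{orbit}(ii) and \eqref{tstar},
$$|e^{-it'}y-v_{I_j}(t')|\le\rho+1+CT^\ga|t_*-t|+CQ_jT^{\ga-1}\le C\rho\le T^{a/4}.$$
Also $|(w,x^\perp)|\le CT^{\ga+2a}\le T^{\ga+3a}$. So the first two factors of $\tilde\chi_{I_j}$ equal $1$.

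The third factor equals $1$ if $t'\ge5T$. If $t'<5T$, then $t<\frac{11}2T$, and therefore $j>j_0$. Lemma \ref{orbit}(iii) then gives $|e^{-it'}w-R_{j-1}(p)|\le C\rho$, so the third factor again equals $1$. This proves \eqref{read}.

Now suppose that a term of \eqref{V} with $I\in\I_j$ and time $t'$ has $\chi_I(t',x)\ne0$. By \eqref{tstar} and Lemma \ref{clock}, $t'=t_*+2\pi l$ with $|l|\le Q_j$. By \eqref{read} and (a), $I=I_j(p)$. In particular at most two levels $j$ contribute, and for these $T_j$ is comparable to $t$.

\smallskip
\noindent{\it Step 2: only the present turn contributes.} Consider such a level, and put $I=I_j$ and $\psi=\vf_p(t)-\vf_I(t_*)$. By \eqref{err} and \eqref{tstar}, $|\psi|\le CT^{-a}$. Moreover
$$\vf_p(t)-\vf_I(t_*+2\pi l)=\psi-2\pi l\om^I .$$
By Lemmas \ref{interp} and \ref{small}, the terms with $l\ne0$ contribute at most
$$CQ_j(D_jT^{-a})^N\le Ct^{-3}.$$
If $t_*\in\mathcal J_j$, then $\chi_I(t_*,x)=1$ by \eqref{tstar} and \eqref{read}. By the same two lemmas and Taylor's formula, the term $l=0$ equals
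$$\sum_{|\alpha|<N}\frac{\psi^\alpha}{\alpha!}(\p_\vf^\alpha E_I)(\vf_I(t_*),x)+O(t^{-3})=E_I(\vf_p(t),x)+O(t^{-3}).$$
For the levels with $t_*\notin\mathcal J_j$ there is no term $l=0$, and $\zeta_{I_j}(\vf_p(t))=0$. Summing over $j$ we find
$$V(\vf_p(t),x)=S(x)+\sum_{j\ge j_0}\zeta_{I_j}(\vf_p(t))\big(W_{I_j}(\vf_p(t),x)-S(x)\big)+O(t^{-3}).$$
By \eqref{tele}, $S$ cancels out, and the right-hand side is $W_p(t,x)+O(t^{-3})$.
\end{proof}

We now fix $j_0$. Let $\Gamma_p$ be the Gaussian given by Lemma \ref{gauss} for $W_p$ and $q$. It is continuous in $p\in\Ca$, and
$$\big(i\p_t-H_0-V(\vf_p(t),\cdot)\big)\Gamma_p=\big(W_p-V(\vf_p(t),\cdot)\big)\Gamma_p .$$
On the ball $|x-q(t)|\le\rho(t)$ we use Lemma \ref{match}. Outside this ball, $|W_p-V|\le Ct^C(1+|x-q(t)|^2)$, and we use the tail estimate of Lemma \ref{gauss}. Since
$$e^{-\rho(t)^2/C}=\exp\big(-(\log t)^{1+2b}/C\big)$$
decays faster than any power of $t$, we obtain \eqref{res}. By Lemma \ref{orbit}(i) the ball is contained in $\Sigma_t$, which gives \eqref{loc}. Together with Lemma \ref{norm}, this proves Theorem \ref{thm:main}. \qed

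\appendix

\section{Proof of Lemma \ref{gauss}}\label{appA}

The Wronskian gives $\operatorname{Im}(\dot X_r\overline{X_r})=1$. So $X_r$ does not vanish, and $B_r=\dot X_r/X_r$ satisfies
$$\dot B_r+B_r^2+\Omega_r=0,\qquad \operatorname{Im}B_r=|X_r|^{-2}.$$
Let $L(t)=\int_{t_0}^t\big(\frac12|\dot q|^2-\frac12|q|^2-W(t',q)\big)dt'$. With continuous determinations of the square roots, set
$$\Gamma(t,x)=e^{iL(t)}\prod_{r=1}^d\pi^{-1/4}X_r^{-1/2}\exp\Big(\frac i2B_r(x_r-q_r)^2+i\dot q_r(x_r-q_r)\Big).$$
Substitute this function in the equation and expand in powers of $x-q$. The terms of order two vanish by the equation for $B_r$, those of order one by the equation for $q$, and those of order zero by the definition of $L$. Finally,
$$|\Gamma|^2=\prod_r(\pi|X_r|^2)^{-1/2}e^{-(x_r-q_r)^2/|X_r|^2}$$
is a Gaussian probability density centered at $q$, with variances at most $M^2/2$. The tail estimate follows. \qed

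\section{Proof of Lemma \ref{interp}}\label{appB}

Let $D_0=\lceil D\rceil$, let $M\ge1/b$ be an integer, and consider the power of the Fej\'er kernel
$$J(\psi)=\prod_{r=1}^{n_0}\Big(\frac{\sin(D_0\psi_r/2)}{D_0\sin(\psi_r/2)}\Big)^{2M}.$$
It is a trigonometric polynomial of degree at most $CD$, with $0\le J\le1$ and $J(0)=1$. For $0<|l|\le2Q$, the assumption on $\om$ gives
$$J(2\pi l\om)\le CQ^{-2Mb}\le CQ^{-2}.$$
For $Q$ large, the symmetric matrix $\big(J(2\pi(l-l')\om)\big)_{|l|,|l'|\le Q}$ is thus within distance $\frac12$ of the identity, as an operator on $\ell^1$. Hence there are real numbers $a_{l'}$ with $\sum|a_{l'}|\le2$ such that the function
$$G(\psi)=\sum_{|l'|\le Q}a_{l'}J(\psi+2\pi l'\om)$$
satisfies $G(-2\pi l\om)=\delta_{l,0}$ for $|l|\le Q$. We have $|G|\le2$, and so $|\nabla G|\le CD$ by Bernstein's inequality. Therefore
$$|G(\psi-2\pi l\om)-\delta_{l,0}|\le CD|\psi| .$$

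Fix a real polynomial $P$ with $P(u)=O(u^N)$ at $0$ and $P(u)=1+O((u-1)^N)$ at $1$. Fix also a real trigonometric polynomial $\varsigma$ of one variable with $\varsigma(u)=u+O(u^N)$ at $0$; a Taylor polynomial of $\arcsin$, evaluated at $\sin u$, will do. Then the functions
$$G_\alpha(\psi)=P(G(\psi))\prod_{r=1}^{n_0}\varsigma(\psi_r)^{\alpha_r}$$
have all the required properties. \qed

\end{document}
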